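\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\one{\mathbf 1}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\title{An integral test for strong solutions of one-dimensional SDEs\\ and martingale problems with distributional drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an integral test for the strong solvability of $dY=\sigma(Y)dW$, where $\sigma$ is Borel and lies between two positive constants. It is the Yamada--Watanabe integral, with the squared modulus of continuity replaced by a Schr\"odinger operator built on the local oscillation of $\sigma$. Divergence, for an upper oscillation, implies pathwise uniqueness. Convergence, for a lower oscillation, excludes strong solutions. For non-lacunary coefficients this is a necessary and sufficient condition. We deduce the optimality of the Yamada--Watanabe condition for every modulus in the non-degenerate case, and a characterization by capacities of the removable singular sets. In a random potential of weakly finite quadratic variation the diffusion is a functional of its noise; in a fractional Brownian potential this holds if and only if $H\ge1/2$.
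\end{abstract}

{\bf Key words:} strong solutions; pathwise uniqueness; distributional drift; weak Dirichlet processes; capacity.

{\small\textbf{MSC 2020:} 60H10; 60J55; 60J60; 31C15}

\section{Introduction}

This paper is about deciding when a one-dimensional diffusion is a functional of the noise that drives it. Given a bounded continuous function $\beta$, consider the formal equation
\begin{equation}\label{drift}
dX_t=dW_t+\beta'(X_t)\,dt,\qquad X_0=x_0 .
\end{equation}
Flandoli, Russo and Wolf \cite{FRW} interpreted it as a martingale problem, which is well posed. Bandini and Russo \cite{BR} placed such problems in the framework of \emph{weak Dirichlet processes}, which split uniquely as $X=X^c+A$, with $X^c$ a continuous local martingale and $A$ martingale orthogonal. For \eqref{drift} one has $X^c=x_0+W$. The martingale problem fixes the law of $X$, but it does not say whether $X^c$ determines $X$. After a change of scale, this is the question of the existence of a \emph{strong solution} to
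\begin{equation}\label{sde}
dY_t=\sigma(Y_t)\,dW_t,\qquad Y_0=y_0,
\end{equation}
where $\sigma$ is bounded and bounded away from zero.

Weak existence and uniqueness for \eqref{sde} are completely described by the theorems of Engelbert and Schmidt, see Section 5.5 in \cite{KS}. For strong solutions one has instead a list of sufficient conditions. Yamada and Watanabe \cite{YW} require a modulus of continuity $\omega$ with $\int_0\omega^{-2}=\infty$. Nakao \cite{N} requires bounded variation, and Le Gall \cite{LG} that $|\sigma(x)-\sigma(y)|^2\le|f(x)-f(y)|$ for a monotone $f$. Champagnat and Jabin \cite{CJ} treat $\sigma\in H^{1/2}$. Strong solutions of equations of type \eqref{drift} were obtained in \cite{BC,RT,HLM}, including the case of a Brownian potential.

In the opposite direction, Barlow \cite{B} constructed for every $\alpha<1/2$ non-degenerate $\alpha$-H\"older coefficients without strong solution; his hypotheses are two-sided power bounds on the increments. Recently Hess-Childs and Rowan \cite{HR} constructed time-dependent distributional drifts without strong solution. There is also the abstract criterion of Veretennikov and Krylov \cite{VK}, which involves the whole Wiener chaos expansion of the solution. Explicit dichotomies are known for flows driven by spatially homogeneous noise \cite{LR}. There the distance between two particles is itself a diffusion, which is not the case for \eqref{sde}.

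Our contributions are the following.
\begin{enumerate}
\item Theorem \ref{main} is a two-sided test for \eqref{sde}. It is a dyadic version of the condition
\[
\int_0^1\big\langle \nu,\big(r^2(1-\partial_x^2)+c_r\big)^{-1}\nu\big\rangle\,dr=\infty
\quad\text{for every probability measure }\nu,
\]
where $c_r(x)$ is a squared oscillation of $\sigma$ at the point $x$ and the scale $r$. The condition, for an upper oscillation, implies pathwise uniqueness. Its failure, for a lower oscillation, excludes strong solutions. No regularity of $\sigma$ is assumed.

\item If the oscillation of $\sigma$ decays geometrically under subdivision, the test is necessary and sufficient (Corollary \ref{iff}). For lacunary coefficients the two oscillations need not be comparable, and the test may be inconclusive. So we do not decide every Borel coefficient.

\item The Yamada--Watanabe condition is only needed for the $L^2$ modulus of continuity, and only off a set of zero logarithmic capacity (Theorem \ref{L2}). For the non-degenerate equation \eqref{sde} this contains the four sufficient conditions above.

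\item For \emph{every} modulus with $\int_0\omega^{-2}<\infty$ there is a non-degenerate coefficient with that modulus and no strong solution (Theorem \ref{sharp}).

\item A compact set is a removable singularity for pathwise uniqueness if and only if its logarithmic capacity vanishes. Among $\alpha$-H\"older coefficients, $0<\alpha<1/2$, the same holds with the Riesz capacity of order $\alpha/(1-\alpha)$ (Theorem \ref{remov}).

\item If $\beta$ is a random potential with \emph{weakly finite quadratic variation} in the sense of \cite{BR}, then almost surely $X^c$ determines $X$. For a fractional Brownian potential this happens if and only if $H\ge1/2$ (Theorem \ref{env}).
\end{enumerate}

As in \cite{LG}, we study the local time at zero of the difference of two solutions. Instead of showing directly that it vanishes, we prove that its spatial distribution has finite energy. To this end we follow the interval between the two solutions, in the spirit of the set-valued duals of Diaconis and Fill \cite{DF}.

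\section{Preliminaries and notations}

We set $r_k=2^{-k}$ for $k\in\Z$, $B(x,r)=[x-r,x+r]$ and $\osc(f;I)=\sup_If-\inf_If$. Functions in $H^1=H^1(\R)$ are taken continuous; they satisfy $\|\varphi\|_\infty^2\le\|\varphi\|_2^2+\|\varphi'\|_2^2$. A \emph{coefficient} is a function fulfilling the following.

\begin{hypothesis}\label{H}
$\sigma:\R\to\R$ is Borel and $\lambda\le\sigma\le\lambda^{-1}$ for some $\lambda\in\,]0,1]$.
\end{hypothesis}

Then \eqref{sde} has a weak solution on $\R_+$, unique in law. A solution is \emph{strong} if it is adapted to the completed filtration of $W$. By \cite{YW}, pathwise uniqueness implies that every solution is strong. If this uniqueness holds for every $y_0$, we say that \eqref{sde} is \emph{strongly well posed}.

For local times and the It\^o--Tanaka and occupation formulas we refer to Chapter VI in \cite{RY}. If $Y$ solves \eqref{sde} and $\Phi'$ is Lipschitz, then
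\begin{equation}\label{ito}
\Phi(Y_t)-\frac12\int_0^t(\sigma^2\Phi'')(Y_s)\,ds
\end{equation}
is a square integrable martingale. Moreover $\sup_x\E[L^x_T(Y)^2]\le C(\lambda,T)$.

We put $n=\sigma^{-2}$ and fix $\Psi\in C^1$, with Lipschitz derivative, such that $\Psi''=n$ a.e. For $z>0$ let
\[
n_z(x)=\frac{\Psi(x+z)-2\Psi(x)+\Psi(x-z)}{z^2}=\frac1{z^2}\int(z-|u|)^+\,n(x+u)\,du .
\]

\begin{definition}
Let $c=(c_k)_{k\ge0}$ be a sequence of bounded nonnegative Borel functions, and $\nu$ a finite measure on $\R$. We set
\[
Q_k(\varphi)=\int\big(r_k^2(\varphi'^2+\varphi^2)+c_k\varphi^2\big)dx,\qquad
G_k(\nu)=\sup_{0\ne\varphi\in H^1}\frac{(\int\varphi\,d\nu)^2}{Q_k(\varphi)} .
\]
The \emph{energy} of $\nu$ is $\mathcal I_c(\nu)=\sum_{k\ge0}r_kG_k(\nu)$.
\end{definition}

\begin{remark}\label{Renergy}
We have $G_k(\nu)=\langle\nu,(r_k^2(1-\partial_x^2)+c_k)^{-1}\nu\rangle<\infty$, and the supremum may be restricted to $\varphi\ge0$. The energy decreases when $c$ increases. Its finiteness is not affected by changing finitely many $c_k$, or by multiplying $c$ by a positive constant.
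\end{remark}

\begin{definition}
The \emph{upper oscillation} of $\sigma$ is the sequence
\[
c_k^+(x)=\frac1{r_k}\int_{B(x,r_k)}|\sigma(y)-\sigma(x)|^2dy .
\]
Given any numbers $K_k\ge1$, the corresponding \emph{lower oscillation} is
\[
c_k^-=K_k^{-6}\gamma_k^2,\qquad \gamma_k(x)=\inf_{r_k/4\le z\le2r_k}\osc\big(n_z;B(x,K_kr_k)\big).
\]
\end{definition}

In most applications $K_k$ is a large constant. Since $n_z(y)$ is an average of $n$ over $B(y,z)$,
\begin{equation}\label{gam}
\gamma_k(x)\ge\osc\big(n;B(x,(K_k+2)r_k)\big)-2\sup_{y\in B(x,K_kr_k)}\osc\big(n;B(y,2r_k)\big).
\end{equation}
The oscillations of $n$ and $\sigma$ on any set are comparable, with constants depending on $\lambda$.

\section{Strong solutions: a two-sided integral test}

\subsection{The main result}

\begin{theorem}\label{main}
Assume Hypothesis \ref{H}.
\begin{itemize}
\item[(i)] If $\mathcal I_{c^+}(\nu)=\infty$ for every probability measure $\nu$, then \eqref{sde} is strongly well posed.
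\item[(ii)] If $\mathcal I_{c^-}(\nu)<\infty$ for some probability measure $\nu$ and some choice of $(K_k)$, then for every $y_0$ equation \eqref{sde} has no strong solution, and pathwise uniqueness fails.
\end{itemize}
\end{theorem}

\begin{corollary}\label{iff}
Suppose that $\sigma$ is \emph{non-lacunary}: there are $C,\delta>0$ such that
$\osc(\sigma;I')\le C(|I'|/|I|)^\delta\osc(\sigma;I)$ for all intervals $I'\subset I$ with $|I|\le1$. Set $c_k(x)=\osc(\sigma;B(x,r_k))^2$. The following are equivalent.
\begin{enumerate}
\item Equation \eqref{sde} is strongly well posed.
\item It has a strong solution for some $y_0$.
\item $\mathcal I_c(\nu)=\infty$ for every probability measure $\nu$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $K_k$ equal to a large constant. For large $k$, \eqref{gam} gives $\gamma_k(x)\ge\frac12\osc(n;B(x,r_k))$, hence $c_k^+\le2c_k\le C'c_k^-$. We conclude by Theorem \ref{main} and Remark \ref{Renergy}.
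\end{proof}

The rest of the section proves Theorem \ref{main}. Both items rest on the estimates of Sections \ref{Spairs} and \ref{Stransport}.

\subsection{The excursions of the difference of two solutions}\label{Spairs}

Let $W,W'$ be Brownian motions for the same filtration, with $\langle W,W'\rangle_t=\rho t$ and $\rho\in[0,1]$. Let $Y,Y'$ be adapted solutions of \eqref{sde} driven by $W,W'$, both starting at $y_0$. We fix $T>0$. Throughout the rest of Section 3, constants $C$ depend only on $\lambda$ and $T$, unless otherwise stated.

Let $Z=Y-Y'$, and let $J_t$ be the closed interval with endpoints $Y_t$ and $Y'_t$. With $g_t=\sup\{s<t:Z_s=0\}$ and $g_0=0$, we set
\[
\xi_t=Y_{g_t},\qquad S_t=\sup_{g_t\le s\le t}|Z_s|,\qquad F(B)=\E\int_0^T\one_B(Y_t)\,dL_t^0(Z).
\]
So $\xi_t$ is the point where the two solutions last separated. The mass of $F$ is $\E|Z_T|\le C$.

For $k\in\Z$ let $\varrho_1^k=0$ and
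\begin{gather*}
\tau_i^k=\inf\{t\ge\varrho_i^k:|Z_t|=r_k\},\qquad \varrho_{i+1}^k=\inf\{t\ge\tau_i^k:Z_t=0\},\\
\theta_i^k=\inf\{t\ge\tau_i^k:|Z_t|\in\{0,2r_k\}\}.
\end{gather*}
We call $[\tau_i^k,\theta_i^k[$ a \emph{phase of order $k$}. The phases of order $k$ partition the set $\{Z\ne0,\ r_k\le S<2r_k\}$.

Let $\varphi\ge0$ be bounded and Borel. The balayage formula of Az\'ema and Yor (Theorem VI.4.2 in \cite{RY}) gives $\varphi(\xi_t)R_t=\int_0^t\varphi(\xi_s)\,dR_s$, both for $R=|Z|$ and for $R=|Z|\wedge u$, $u>0$. In the first case it shows that $\varphi(\xi)|Z|-\int_0^\cdot\varphi(Y)\,dL^0(Z)$ is a martingale. We sum its increments over the intervals $[\varrho_i^k\wedge T,\tau_i^k\wedge T]$, which carry $dL^0(Z)$, and get
\begin{equation}\label{count}
0\le\int\varphi\,dF-r_k\,\E\sum_{\tau_i^k\le T}\varphi(\xi_{\tau_i^k})\le r_k\|\varphi\|_\infty .
\end{equation}
The left inequality extends to unbounded $\varphi\ge0$. In the second case we get
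\[
\int\varphi\,dF=\frac12\,\E\int_0^T\varphi(\xi)\,d\big(L^u(Z)+L^{-u}(Z)\big)+\E\big[\varphi(\xi_T)(|Z_T|\wedge u)\big].
\]
Averaging over $u\in[r/2,r]$ yields
\begin{equation}\label{flux}
\int\varphi\,dF\le\frac1r\,\E\int_0^T\varphi(\xi_t)\one_{\{r/2\le|Z_t|\le r\}}\,d\langle Z\rangle_t+r\|\varphi\|_\infty .
\end{equation}

For $a\in\R$ and $k\in\Z$ we define
\[
V_k(a)=\frac1{r_k}\E\int_0^T\one_{\{a\in J_t,\ S_t\le r_k\}}dt+\E\int_0^T\one_{\{r_k\le S_t<2r_k\}}\,d\big(L^a_t(Y)+L_t^a(Y')\big),
\]
and $u_k=\int V_k\,dF$.

\begin{lemma}\label{LV}
\begin{itemize}
\item[(i)] $\sum_{k\in\Z}V_k(a)\le C$ for every $a$. In particular $\sum_ku_k\le C$.
\item[(ii)] Let $f$ be the positive or the negative part of $\Psi'-\Psi'(a)$. For every Borel set $B$,
\begin{equation}\label{star}
\E\sum_{\tau_i^k\le T}\one_B(\xi_{\tau_i^k})\int_{J_{\tau_i^k}}f(x)\,dx\le\int_Bf\,dF+\frac12r_kV_k(a).
\end{equation}
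\item[(iii)] $\int F(B(b,4r_k))^2\,db\le Cr_k(u_k+r_k)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The local time terms add up to at most $C$. Neither solution spends positive time at $a$, and $|Z|\le S$. So the other terms add up to at most
\begin{equation}\label{straddle}
2\,\E\int_0^T\frac{\one_{\{a\in\operatorname{int}J_t\}}}{|Z_t|}\,dt .
\end{equation}
For $p\in[0,1]$ the martingale $M=pY+(1-p)Y'$ satisfies $d\langle M\rangle\ge\frac12\lambda^2dt$, because $\rho\ge0$. By the occupation formula, $\E\int_0^T\psi(M_t)dt\le C\|\psi\|_1$ for $\psi\ge0$. Integration in $p$ gives
\[
\E\int_0^T\frac{\one_{\{Z_t\ne0\}}}{|Z_t|}\int_{J_t}\psi(x)\,dx\,dt\le C\|\psi\|_1 .
\]
We let $\psi$ approximate the Dirac mass at $a$. Fatou's lemma then bounds \eqref{straddle} by $C$.

(ii) Here we use that $Y$ and $Y'$ have the same coefficient. Apply \eqref{ito} to a primitive of $f$, noting that $\sigma^2f'$ equals $\one_{]a,\infty[}$ or $-\one_{]-\infty,a[}$. While $Z$ keeps its sign, the nonnegative process $\int_{J_t}f$ is therefore a martingale plus the drift $\frac12\one_{\{a\in J_t\}}dt$.

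Fix $l>k$, and use this between each $\tau_i^l$ and the next time at which $|Z|\in\{0,r_k\}$. These intervals are disjoint. On each of them $S\le r_k$ and $\xi$ is constant, and every $\tau^k_{i'}$ is the right end of one of them. Hence the left-hand side of \eqref{star} is at most the same expression with $l$ in place of $k$, plus $\frac12r_kV_k(a)$.

Since $f$ is Lipschitz, at $t=\tau_i^l$ we have
\[
\int_{J_t}f\le r_lf(\xi_t)+Cr_l\big(|Y_t-\xi_t|+r_l\big).
\]
By \eqref{count}, the first terms contribute at most $\int_Bf\,dF$, and the expected number of times $\tau_i^l\le T$ is at most $C/r_l$. Doob's inequality on the disjoint intervals $[\varrho_i^l\wedge T,\tau_i^l\wedge T]$ gives $\E\sum_{\tau_i^l\le T}|Y_{\tau_i^l}-\xi_{\tau_i^l}|^2\le C$. By the Cauchy--Schwarz inequality the remaining terms contribute $O(\sqrt{r_l})$. We let $l\to\infty$.

(iii) Add the two inequalities \eqref{star} for $B=B(a,\delta r_k)$, where $\delta=\lambda^4/8$. The function $|\Psi'(x)-\Psi'(a)|$ lies between $\lambda^2|x-a|$ and $\lambda^{-2}|x-a|$. Using \eqref{count} we find
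\[
\tfrac14\lambda^2r_k\big(F(B)-r_k\big)\le\tfrac18\lambda^2r_kF(B)+r_kV_k(a),
\]
that is, $F(B(a,\delta r_k))\le C(V_k(a)+r_k)$. Let $I$ run over a partition of $\R$ into intervals of length $\delta r_k$. Then
\[
\int F(B(b,4r_k))^2db\le Cr_k\sum_IF(I)^2\le Cr_k\int F(B(a,\delta r_k))\,F(da),
\]
and the claim follows.
\end{proof}

We now estimate how far the two solutions travel after separating. Let $\pi_k^+(b)$ be $r_k$ times the expected number of phases of order $k$ which contain a time $t\le T$ with $\xi_t<b\le\min J_t$. Define $\pi_k^-(b)$ in the same way, with the condition $\max J_t\le b<\xi_t$.

\begin{lemma}\label{Lpi}
$\|\pi_k^\pm\|_2^2\le Cr_ku_k$ for every $k\in\Z$.
\end{lemma}

\begin{proof}
By symmetry we consider $\pi_k^+$. By \eqref{count}, $\pi_k^+(b)\le F(]-\infty,b[)$. For $a<b$, the phases with $\xi\in\,]a,b[$ likewise contribute at most $F(]a,b[)$.

Let $N$ be the expected number of the other phases counted in $\pi_k^+(b)$, those with $\xi\le a$. During a phase, $\min J$ is one of the martingales $Y,Y'$. We apply Tanaka's formula to $(\min J-a)^+$, from the start of the phase until its end, or $T$, or the first time when $\min J\ge b$. This gives
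\[
(b-a)N\le\E\sum_{\tau_i^k\le T}\one_{\{\xi_{\tau_i^k}\le a\}}\big(\min J_{\tau_i^k}-a\big)^++\frac12V_k(a).
\]
The function $f=(\Psi'-\Psi'(a))^+$ vanishes on $B=\,]-\infty,a]$, and $\int_Jf\ge\lambda^2|J|(\min J-a)^+$. So \eqref{star} bounds the right-hand side by $CV_k(a)$. We have proved that
\[
\pi_k^+(b)\le F(]a,b[)+\frac{Cr_kV_k(a)}{b-a}\qquad\text{for all }a<b,
\]
and Lemma \ref{Lreal} concludes.
\end{proof}

\subsection{A transport estimate}\label{Stransport}

Fix $j\ge0$ and write $r=r_j$. With $t_0=0$, set
\[
s_i=\inf\{t\ge t_{i-1}:r/2\le|Z_t|\le r\},\qquad t_i=\inf\{t\ge s_i:|Z_t|\in\{r/4,2r\}\}.
\]
The intervals $[s_i,t_i]$ cover $\{r/2\le|Z|\le r\}$ and are contained in $\{r/4\le|Z|\le2r\}$. We introduce the increasing process
\[
U_t=\frac1r\int_0^t\one_{\{r/8\le|Z|\le4r\}}\,d\langle Z\rangle+r\,\#\{i:s_i\le t\}.
\]
If $\tau$ is a stopping time and $d_\tau$ is the first zero of $Z$ after $\tau$, then on $\{\tau<\infty\}$
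\begin{equation}\label{pot}
\E[U_{d_\tau}-U_{\tau-}\,|\,\mathcal F_\tau]\le20r .
\end{equation}
Indeed, the expected local time of $|Z|$ at a level $u$ before $d_\tau$ is at most $2u$, so the integral contributes at most $16r$. Next, after $s_i$ the process $|Z|$ reaches $2r$ before $r/4$ with probability at most $3/7$. From $r/4$ it reaches $r/2$ before $0$ with probability at most $1/2$. So $s_{i+1}$ precedes the next zero with probability at most $5/7$, and the counting term contributes at most $7r/2$.

The next result compares, at a cost summable over the scales, the position of the two solutions with the point where they separated.

\begin{proposition}\label{Ptransport}
There are numbers $e_j\ge0$, with $\sum_{j\ge0}e_j\le C$, such that for every measurable process $\eta$ with $\eta_t\in J_t$,
\begin{align}
\E\int_0^T\varphi(\xi_t)\,dU_t&\le C\int\varphi\,dF,&&\varphi\ge0\text{ Borel},\label{T1}\\
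\E\int_0^T|\varphi(\eta_t)-\varphi(\xi_t)|\,dU_t&\le\sqrt{r_je_j}\,\|\varphi'\|_2,&&\varphi\in H^1.\label{T2}
\end{align}
\end{proposition}

\begin{proof}
The measure $dU$ is carried by the intervals $[\tau_i^{j+3},\varrho_{i+1}^{j+3}[$. So \eqref{T1} follows from \eqref{pot} and \eqref{count}.

The left-hand side of \eqref{T2} is at most $\int|\varphi'(b)|P(b)\,db$, where $P(b)$ is the expected $dU$-measure of the times $t\le T$ at which $b$ lies strictly between $\xi_t$ and $\eta_t$. Consider such a time with $r/8\le|Z_t|\le4r$ and, say, $\xi_t<b<\eta_t$. Either $\xi_t\in B(b,4r)$, or $\xi_t<b-4r\le\min J_t$. In the second case $t$ belongs to a phase of some order $k\le j+3$ which is counted in $\pi_k^+(b-4r)$.

We use \eqref{T1} in the first case. In the second we use \eqref{pot}, at the first time of the phase when $\min J\ge b-4r$. This gives
\[
P(b)\le CF(B(b,4r))+C\sum_{k\le j+3}\frac{r_j}{r_k}\big(\pi_k^+(b-4r)+\pi_k^-(b+4r)\big).
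\]
By Lemmas \ref{LV}-(iii) and \ref{Lpi}, $\|P\|_2\le\sqrt{r_je_j}$, where
\[
\sqrt{e_j}=C\sqrt{u_j+r_j}+C\sum_{k\le j+3}2^{(k-j)/2}\sqrt{u_k}.
\]
Young's inequality for convolutions and Lemma \ref{LV}-(i) give $\sum_{j\ge0}e_j\le C$.
\end{proof}

We apply this to the occupation density $m_j=m_j^Y+m_j^{Y'}$, where
\[
m_j^Y(x)=\E\sum_i\big(L^x_{t_i\wedge T}(Y)-L^x_{s_i\wedge T}(Y)\big)
\]
and $m_j^{Y'}$ is defined likewise. Each time belongs to an interval $[s_i,t_i]$ for at most four values of $j$. Hence $\sum_jm_j\le C$ everywhere, and $\|m_j\|_1+\|m_j\|_2\le C$. Consequently
\begin{equation}\label{eps}
\varepsilon_j:=\int m_j\,dF+e_j+r_j\qquad\text{satisfies}\qquad\sum_{j\ge0}\varepsilon_j\le C .
\end{equation}

\begin{lemma}\label{Lm}
We have $m_j\in H^1$ and, for every $\eta$ as in Proposition \ref{Ptransport},
\[
r_j\|m_j'\|_2^2+\E\int_0^Tm_j(\eta_t)\,dU_t\le C\varepsilon_j .
\]
\end{lemma}

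\begin{proof}
By \eqref{T1}, the expected number of times $s_i\le T$ is finite. By Tanaka's formula,
\[
m_j^Y(x)=\E\sum_{s_i\le T}\big(|Y_{t_i\wedge T}-x|-|Y_{s_i}-x|\big).
\]
So $m_j$ is Lipschitz and integrable, and $m_j''$ is a finite measure with $-m_j''\le2\,\E\sum_{s_i\le T}(\delta_{Y_{s_i}}+\delta_{Y'_{s_i}})$. An integration by parts gives $m_j\in H^1$ and
\[
r\|m_j'\|_2^2\le2\,\E\int_0^T\big(m_j(Y_t)+m_j(Y_t')\big)dU_t\le C\int m_j\,dF+4\sqrt{re_j}\,\|m_j'\|_2,
\]
where we used Proposition \ref{Ptransport}. Thus $r\|m_j'\|_2^2\le C\varepsilon_j$. The other bound follows from the same proposition.
\end{proof}

\subsection{Pathwise uniqueness}

\begin{proof}[Proof of Theorem \ref{main}-(i)]
Let $Y,Y'$ be driven by the same Brownian motion, so that $d\langle Z\rangle=|\sigma(Y)-\sigma(Y')|^2dt$. We show that $F$ has finite energy. Fix $j\ge0$ and write $r=r_j$, $c=c_j^+$, $m=m_j$.

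If $|x-y|\le r$, we average the inequality $|\sigma(x)-\sigma(y)|^2\le2|\sigma(x)-\sigma(w)|^2+2|\sigma(y)-\sigma(w)|^2$ over $w\in B(x,r)\cap B(y,r)$. This gives
\[
|\sigma(x)-\sigma(y)|^2\le4\max(c(x),c(y)).
\]
Let $\eta_t=Y_t$ if $c(Y_t)\ge c(Y'_t)$, and $\eta_t=Y'_t$ otherwise. Set
\[
\mu(B)=\frac1r\,\E\int_0^T\one_B(\eta_t)\one_{\{r/2\le|Z_t|\le r\}}\,d\langle Z\rangle_t .
\]
By the occupation formula, $\mu(dx)\le Cr^{-1}c(x)m(x)\,dx$. By Lemma \ref{Lm}, $\int m\,d\mu\le C\varepsilon_j$. Therefore, for $0\le\varphi\in H^1$,
\[
\Big(\int\varphi\,d\mu\Big)^2\le\int m\,d\mu\int_{\{m>0\}}\frac{\varphi^2}m\,d\mu\le\frac{C\varepsilon_j}r\int c\,\varphi^2dx .
\]
By \eqref{flux} and \eqref{T2}, and since $\varepsilon_j\ge e_j+r$,
\[
\int\varphi\,dF\le\int\varphi\,d\mu+\sqrt{re_j}\,\|\varphi'\|_2+r\|\varphi\|_\infty\le C\Big(\frac{\varepsilon_j}r\,Q_j(\varphi)\Big)^{1/2}.
\]
Thus $r_jG_j(F)\le C\varepsilon_j$, and $\mathcal I_{c^+}(F)<\infty$ by \eqref{eps}. The assumption forces $F=0$. So $\E|Z_T|=0$, for every $T$.
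\end{proof}

\subsection{Absence of strong solutions}

We return to a general $\rho\in[0,1]$. The two solutions run on the same clock, so they cannot move in parallel through regions whose mean exit times differ. The next lemma quantifies this. We fix $j\ge0$ and write $r=r_j$, $K=K_j$, $\ell=(K+4)r$.

\begin{lemma}\label{Llower}
Let $\tau$ be a stopping time with $r/4\le|Z_\tau|\le2r$ on $\{\tau<\infty\}$. Let $\tau'$ be the first later time when $|Y-Y_\tau|=\ell$, and $\tau''$ the first later time when $|Z-Z_\tau|=r/8$. Then, on $\{\tau<\infty\}$,
\[
r^2\sup_{B(Y_\tau,r)}\gamma_j^2\le CK^4\,\E\big[\langle Z\rangle_{\tau'\wedge\tau''}-\langle Z\rangle_\tau\,\big|\,\mathcal F_\tau\big].
\]
\end{lemma}

\begin{proof}
All expectations are conditional on $\mathcal F_\tau$. Put $x=Y_\tau$, $z=Z_\tau$ and $q=\E[\langle Z\rangle_{\tau'}-\langle Z\rangle_\tau]$. Since $\E[\tau'-\tau]\le C\ell^2$, we have $q\le C\ell^2$. Let $\Theta(y)=\Psi(y)-\Psi(y-z)$.

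Take $x-\ell\le a<x<b\le x+\ell$. Let $\zeta$ be the exit time of $Y$ from $]a,b[$ after $\tau$, and $\Delta=Z_\zeta-z$. Then $\E\Delta=0$ and $\E\Delta^2\le q$. By \eqref{ito}, the expected increments of $\Psi(Y)$ and of $\Psi(Y')$ over $[\tau,\zeta]$ both equal $\frac12\E[\zeta-\tau]$. Hence
\[
\Theta(x)=\E\big[\Psi(Y_\zeta)-\Psi(Y_\zeta-z-\Delta)\big].
\]
Since $\Psi'$ is Lipschitz,
\[
|\Psi(Y_\zeta-z-\Delta)-\Psi(Y_\zeta-z)+\Psi'(x-z)\Delta|\le C(\ell|\Delta|+\Delta^2).
\]
It follows that
\[
\Big|\frac{b-x}{b-a}\Theta(a)+\frac{x-a}{b-a}\Theta(b)-\Theta(x)\Big|=|\E\,\Theta(Y_\zeta)-\Theta(x)|\le C\ell\sqrt q .
\]
By continuity this holds almost surely for all such $a,b$. We take first $a=x-\ell$ with $b$ arbitrary, then $b=x+\ell$ with $a$ arbitrary. This shows that, on $B(x,\ell)$, the function $\Theta$ is within $C\ell\sqrt q$ of the affine function which agrees with it at $x-\ell$ and $x$.

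Now $z^2n_{|z|}(y)=\Theta(y+z)-\Theta(y)$, and an affine function contributes a constant to this difference. So the oscillation of $n_{|z|}$ on $B(x,\ell-2r)$ is at most $C\ell\sqrt q/r^2$. Hence $r^2\gamma_j^2\le CK^2q$ on $B(x,r)$.

Finally let $q_0$ be the expectation in the statement. We have $\P(\tau''<\tau')\le64q_0/r^2$, and therefore $q\le q_0+C\ell^2\,\P(\tau''<\tau')\le CK^2q_0$.
\end{proof}

\begin{proposition}\label{PQ}
For the forms associated with $c^-$ we have $Q_j(m_j)\le Cr_j\varepsilon_j$.
\end{proposition}

\begin{proof}
Write $m=m_j$. Let $I$ be one of the intervals $[ir,(i+1)r]$, let $I^*$ be its closed $\ell$-neighborhood, and put $\gamma_I=\sup_I\gamma_j$. We define successive \emph{visits}. A visit starts at the first time $\tau$, after the end of the previous one, when $Y\in I$ and $r/4\le|Z|\le2r$. It ends at the time $\tau'$ of Lemma \ref{Llower}. Let $N_I$ be the expected number of visits started by time $T$.

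The expected local time of $Y$ at any point during a visit is at most $\ell$. So $\int_Im_j^Y\le r\ell N_I$.

On $[\tau,\tau'\wedge\tau'']$ we have $Y\in I^*$ and $r/8\le|Z|\le4r$. At most one of these intervals straddles $T$. In that case $Y_T\in I^*$, and the conditional expectation of the remaining increase of $\langle Z\rangle$ is at most $r^2$. Summing Lemma \ref{Llower} over the visits, we get
\[
r^2\gamma_I^2N_I\le CK^4r\Big(\E\int_0^T\one_{I^*}(Y_t)\,dU_t+r\,\P(Y_T\in I^*)\Big).
\]
The same argument applies to $Y'$. Hence $\gamma_I^2\int_Im\le CK^5r\,\mu(I^*)$, where
\[
\mu=\E\Big[\int_0^T(\delta_{Y_t}+\delta_{Y'_t})\,dU_t+r(\delta_{Y_T}+\delta_{Y'_T})\Big].
\]
By Lemma \ref{Lm}, $\int m\,d\mu\le C\varepsilon_j$.

Let $o_I=\osc(m;I^*)$, so that $o_I^2\le CKr\int_{I^*}m'^2$. On $I$ we have $m^2\le(\inf_{I^*}m+o_I)m$, hence $m^2\le2m\inf_{I^*}m+o_I^2$. Each point lies in at most $CK$ intervals $I^*$, and $\gamma_I\le C$. Therefore
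\[
\int\gamma_j^2m^2dx\le CK^5r\sum_I\mu(I^*)\inf_{I^*}m+Cr\sum_Io_I^2\le CK^6r\int m\,d\mu+CK^2r^2\|m'\|_2^2 .
\]
By Lemma \ref{Lm}, $\int c_j^-m^2dx\le Cr\varepsilon_j$ and $r^2(\|m'\|_2^2+\|m\|_2^2)\le Cr\varepsilon_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}-(ii)]
Suppose that $Y=\mathfrak F(W)$ is a strong solution, with $\mathfrak F$ a Borel map of $C(\R_+)$ into itself. Let $\tilde W$ be an independent Brownian motion. For $0\le\rho<1$ set $W'=\rho W+\sqrt{1-\rho^2}\,\tilde W$ and $Y'=\mathfrak F(W')$. This is a pair as in Section \ref{Spairs}; we take $T=1$.

\emph{Step a).} As $\rho\to1$, $W'$ converges to $W$ and its law does not change. By Lusin's theorem, $\sup_{t\le1}|Z_t|\to0$ in probability.

\emph{Step b).} For each $x$, almost surely $dL^x(Y)$ does not charge $\{Z=0\}\cap[0,1]$. In this step constants may depend on $\rho$. The martingale $R=(Y-x,Y'-x)$ has a bounded, uniformly elliptic covariance. It\^o's formula for the convex function $(\delta^2+|p|^2)^{1/2}$ gives, as $\delta\to0$, $\E\int_0^1|R_t|^{-1}dt<\infty$. Take a smooth $\chi\ge0$, supported in the unit disc, with $\chi(0)=1$. Integration by parts for $|Y-x|\chi(R/\delta)$ yields
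\[
\E\int_0^1\chi(R_t/\delta)\,dL_t^x(Y)\le C\delta+\frac C\delta\,\E\int_0^1\one_{\{|R_t|\le\delta\}}dt .
\]
The right-hand side tends to zero with $\delta$, which proves the claim.

\emph{Step c).} Fix $j_0\ge0$. By Step b) and the definition of $m_j$,
\[
\E[L_1^x(Y)]\le\sum_{j\ge j_0}m_j(x)+C\,\P\Big(\sup_{t\le1}|Z_t|>r_{j_0}\Big)^{1/2}.
\]
By Proposition \ref{PQ}, \eqref{eps} and the Cauchy--Schwarz inequality,
\[
\sum_{j\ge j_0}\int m_j\,d\nu\le\sum_{j\ge j_0}\big(G_j(\nu)Q_j(m_j)\big)^{1/2}\le C\Big(\sum_{j\ge j_0}r_jG_j(\nu)\Big)^{1/2},
\]
with $C$ independent of $\rho$. We let $\rho\to1$ and then $j_0\to\infty$, and obtain $\int\E[L_1^x(Y)]\,\nu(dx)=0$.

But $Y$ is a time-changed Brownian motion with $\langle Y\rangle_1\ge\lambda^2$, so $\E[L_1^x(Y)]>0$ for every $x$. This contradiction shows that there is no strong solution. By \cite{YW}, pathwise uniqueness fails.
\end{proof}

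\section{Applications and examples}

\subsection{Moduli of continuity}

For an open interval $O$ and a function $f$ we set
\[
D_O^f(r)=\frac1r\iint_{O\times O}\one_{\{|x-y|\le r\}}|f(x)-f(y)|^2\,dx\,dy .
\]
A point is \emph{regular} for $f$ if it has a bounded neighborhood $O$ with $\int_0^1dr/D_O^f(r)=\infty$. Since $rD_O^f(r)$ is nondecreasing, this is equivalent to $\sum_{k\ge0}r_k/D_O^f(r_k)=\infty$.

The $s$-energy of a measure $\nu$ is $\iint|x-y|^{-s}\nu(dx)\nu(dy)$; for $s=0$ the kernel is $\log^+(1/|x-y|)$. For a closed set $E$ we write $\mathrm{Cap}_s(E)=0$ if $E$ carries no probability measure of finite $s$-energy. Let $\ell_k$ decrease geometrically to zero, and let $\mathcal P_k$ be a partition of $\R$ into intervals of length $\ell_k$. The sum $\sum_{I\in\mathcal P_k}\nu(I)^2$ is comparable to $\nu\otimes\nu(|x-y|\le\ell_k)$. So a finite measure $\nu$ has finite $s$-energy if and only if
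\begin{equation}\label{cap}
\sum_k\ell_k^{-s}\sum_{I\in\mathcal P_k}\nu(I)^2<\infty .
\end{equation}

\begin{theorem}\label{L2}
If all points outside a closed set $E$ with $\mathrm{Cap}_0(E)=0$ are regular for $\sigma$, then \eqref{sde} is strongly well posed.
\end{theorem}

\begin{remark}
Under the condition of \cite{YW} every point is regular. The same is true under the conditions of \cite{N,LG,CJ} recalled in the Introduction, each of which gives $D_O^\sigma(r)=O(r)$. That bound alone, which is local $B^{1/2}_{2,\infty}$ regularity, is now sufficient.
\end{remark}

\begin{proof}[Proof of Theorem \ref{L2}]
Let $\mathcal I_{c^+}(\nu)<\infty$, and let $O$ be a bounded open interval with $\nu(O)>0$. Choose $\varphi\in C_c^\infty(O)$ with $\int\varphi\,d\nu>0$. For large $k$ we have $Q_k(\varphi)\le C(r_k^2+D_O^\sigma(r_k))$. So $\sum_kr_k/(r_k^2+D_O^\sigma(r_k))$ converges. Then $D_O^\sigma(r_k)\ge r_k^2$ eventually, and $\sum_kr_k/D_O^\sigma(r_k)<\infty$. Thus $\nu$ does not charge the set of regular points.

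Since $c^+$ is uniformly bounded, Lemma \ref{Lenergy}-(i) with $\ell=r_k$ gives \eqref{cap} for $s=0$. So $\nu(E)=0$ as well. Hence $\nu=0$, and Theorem \ref{main}-(i) applies.
\end{proof}

\begin{proposition}\label{rough}
Equation \eqref{sde} has no strong solution if, on some open interval $O$, one of the following holds.
\begin{itemize}
\item[(a)] There are $C,\delta>0$ and a positive function $\omega$, with $\omega(r)r^{-\delta}$ nondecreasing and $\int_0\omega^{-2}<\infty$, such that $C^{-1}\omega(r/C)\le\osc(\sigma;B(x,r))\le C\omega(Cr)$ for all $x\in O$ and all small $r$.
\item[(b)] There is $H\in\,]0,1/2[$ such that, for every $\delta>0$, $r^{H+\delta}\le\osc(\sigma;B(x,r))\le r^{H-\delta}$ for all $x\in O$ and all $r\le r(\delta)$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\nu$ be the uniform distribution on a compact interval $O'\subset O$. By the Cauchy--Schwarz inequality, $G_k(\nu)\le C/\inf_{O'}c_k^-$.

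In case (a), take $K_k$ equal to a large constant. Then \eqref{gam} gives $\gamma_k\ge\omega(r_k)$ on $O'$ for large $k$. In case (b), take $K_k=r_k^{-\kappa}$ with $\kappa=(1-2H)/10$, and choose $\delta$ with $(1-\kappa)(H+\delta)<H-\delta$. Then \eqref{gam} gives $\gamma_k\ge r_k^H$, hence $c_k^-\ge r_k^{2H+6\kappa}$, on $O'$ for large $k$. In both cases $\mathcal I_{c^-}(\nu)<\infty$.
\end{proof}

\begin{theorem}\label{sharp}
Let $\omega$ be positive and nondecreasing on $]0,1]$. Equation \eqref{sde} has a strong solution for every coefficient such that $|\sigma(x)-\sigma(y)|\le\omega(|x-y|)$ for $0<|x-y|\le1$ if and only if $\int_0^1\omega^{-2}=\infty$.
\end{theorem}

\begin{proof}
Sufficiency is the theorem of \cite{YW}, and also follows from Theorem \ref{L2}. Suppose that the integral converges. Then $b_i=r_i/\omega(r_i)^2$, $i\ge0$, is summable. Define $a_k>0$ by $r_k/a_k^2=\sum_{i\ge0}2^{-|i-k|/2}b_i$. We have
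\[
a_k\le\omega(r_k),\qquad\sum_k\frac{r_k}{a_k^2}<\infty,\qquad2^{-3/4}\le\frac{a_{k+1}}{a_k}\le2^{-1/4}.
\]
Consider the Takagi-type function $f(x)=\sum_{k\ge0}a_k\dist(2^kx,\Z)$. Summing two geometric series, $|f(x)-f(y)|\le Ca_k$ when $|x-y|\le2r_k$. So $\sigma=1+f/C$ has modulus $\omega$.

On a dyadic interval of length $r_k$, the value of $f$ at the midpoint exceeds the mean of its values at the endpoints by exactly $a_k/2$. So its oscillation there is at least $a_k/2$. Proposition \ref{rough}-(a) applies, with the modulus that interpolates $r_k\mapsto a_k$ linearly in logarithmic coordinates.
\end{proof}

\subsection{Removable singularities}

Let $E$ be compact and $0\le\alpha<1/2$. We denote by $\mathcal S_\alpha(E)$ the set of coefficients which are locally Lipschitz on $\R\setminus E$ and, if $\alpha>0$, $\alpha$-H\"older continuous on $\R$.

\begin{theorem}\label{remov}
Let $s=\alpha/(1-\alpha)$. If $\mathrm{Cap}_s(E)=0$, then \eqref{sde} is strongly well posed for every $\sigma\in\mathcal S_\alpha(E)$. Otherwise there is $\sigma\in\mathcal S_\alpha(E)$ for which it has no strong solution.
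\end{theorem}

\begin{proof}
Put $\ell_k=r_k^{1-\alpha}$, so that $\ell_k/r_k=\ell_k^{-s}$. If $\sigma\in\mathcal S_\alpha(E)$, then $c_k^+\le Cr_k^2/\ell_k^2$. A measure with $\mathcal I_{c^+}(\nu)<\infty$ is carried by $E$, by the proof of Theorem \ref{L2}. It satisfies \eqref{cap}, by Lemma \ref{Lenergy}-(i). This proves the first assertion. For the second, let $\nu$ be a probability measure on $E$ with finite $s$-energy.

\emph{The case $\alpha>0$.} Let $E_k$ be the union of the dyadic intervals of length $r_k$ at distance at most $2\ell_k$ from $E$. Set
\[
\sigma(x)=1+\sum_{k\ge0}r_k^\alpha\dist(2^kx,\Z)\one_{E_k}(x).
\]
The $k$-th term is bounded by $r_k^\alpha$ and is $r_k^{\alpha-1}$-Lipschitz, and the sum is locally finite off $E$. So $\sigma\in\mathcal S_\alpha(E)$. As above, $\sigma$ oscillates by at least $r_k^\alpha/2$ on each interval composing $E_k$. Take $K_k=2^p$, with $p$ a large integer. For $k\ge p$, \eqref{gam} gives $\gamma_k(x)\ge r_k^\alpha$ whenever $\dist(x,E)\le\ell_k$. Lemma \ref{Lenergy}-(ii) and \eqref{cap} give $\mathcal I_{c^-}(\nu)<\infty$.

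\emph{The case $\alpha=0$.} Let $M=2^{11}$. We call \emph{cells} the intervals $I=[iM^{-j},(i+1)M^{-j}[$, $j\ge0$, with $\nu(I)>0$, and we call $j(I)=j$ the generation of $I$. Define
\[
\nu^*(I)=\max_{I'\supset I}2^{j(I')-j(I)}\nu(I'),\qquad a_I=\big(\nu(I)/\nu^*(I)\big)^{1/2}\le1,
\]
the maximum being over the cells containing $I$. By \eqref{cap},
\begin{equation}\label{sumcells}
\sum_I\frac{\nu(I)^2}{a_I^2}=\sum_I\nu(I)\nu^*(I)\le2\sum_{I'}\nu(I')^2<\infty .
\end{equation}
The cells $I'\subset I$ of generation $j(I)+d$ satisfy $\sum a_{I'}^2\le2^da_I^2$, hence $\sum a_{I'}|I'|\le(2/M)^{d/2}a_I|I|$. Summing over $d\ge1$ we get
\begin{equation}\label{fine}
\sum_{I'\subsetneq I}a_{I'}|I'|\le a_I|I|/31 .
\end{equation}

Let $I^-$ be the left half of $I$, and set $n=3+\sum_I\pm a_I\one_{I^-}$. The terms of generation less than $j(I)$ are constant on $I$. So we can choose the signs, generation after generation, to keep all partial sums in $[2,4]$. By \eqref{fine} the series converges a.e.; where it does not we put $n=3$.

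Off $E$ the sum is locally finite, and $n$ has isolated jumps. We remove these jumps by linear interpolation on small disjoint intervals. A small neighborhood of each jump meets finitely many cells. So we can ensure that, for every cell $I$, the total change in $L^1(I)$ is at most $a_I|I|/31$. Then $\sigma=n^{-1/2}\in\mathcal S_0(E)$.

On a cell $I$, the function $n$ is a constant plus $\pm a_I\one_{I^-}$, up to an error of $L^1$ norm at most $a_I|I|/15$. For $z\le|I|/8$, the averages of $n_z$ over the middle halves of $I^-$ and of $I\setminus I^-$ therefore differ by at least $a_I/2$.

Take $K_k=16M$. For $k\ge4$ choose $j$ with $16r_k\le M^{-j}<16Mr_k$. Then $\gamma_k\ge a_I/2$ on every cell of generation $j$, and Lemma \ref{Lenergy}-(ii) gives
\[
r_kG_k(\nu)\le C\sum_{j(I)=j}\nu(I)^2/a_I^2 .
\]
Each $j$ is used eleven times, so $\mathcal I_{c^-}(\nu)<\infty$ by \eqref{sumcells}.
\end{proof}

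\subsection{Martingale problems with distributional drift}

Let $\beta$ be bounded and continuous, and set $h(x)=\int_0^xe^{-2\beta}$. Following \cite{FRW} (see also Section 4.5 in \cite{BR}), a continuous process $X$ with $X_0=x_0$ solves \eqref{drift} if
\[
f(X_t)-\int_0^t\mathcal Lf(X_s)\,ds,\qquad\mathcal Lf=\tfrac12e^{-2\beta}(e^{2\beta}f')',
\]
is a local martingale for every $f=\phi\circ h$ with $\phi\in C^2$. Equivalently, $Y=h(X)$ solves \eqref{sde} with $\sigma=e^{-2\beta}\circ h^{-1}$. By the $C^{0,1}$ chain rule of Section 3.4 in \cite{BR}, $X$ is a weak Dirichlet process and
\[
X^c=x_0+\int_0^\cdot(h^{-1})'(Y)\,dY=x_0+W .
\]
We say that $X^c$ \emph{determines} $X$ if $X$ is adapted to the completed filtration of $X^c$, that is, if $Y$ is a strong solution.

A continuous process $(\beta_x)_{x\in[0,1]}$ will be extended to $\R$ by constants. According to the same section of \cite{BR}, it has \emph{weakly finite quadratic variation} if the random variables $u^{-1}\int_0^1|\beta_{x+u}-\beta_x|^2dx$, for small $u>0$, form a tight family. Below, \eqref{drift} is solved for each fixed realization of $\beta$.

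\begin{theorem}\label{env}
\begin{itemize}
\item[(i)] If every point is regular for $\beta$, then $X^c$ determines $X$. If $\omega$ is as in Theorem \ref{sharp} and $\int_0^1\omega^{-2}<\infty$, there is a potential with modulus $\omega$ for which it does not.
\item[(ii)] If $\beta$ is a continuous process with weakly finite quadratic variation, then $X^c$ determines $X$ for almost every realization of $\beta$.
\item[(iii)] Let $\beta$ be a fractional Brownian motion on $[0,1]$ with index $H$. For almost every realization, $X^c$ determines $X$ if $H\ge1/2$, and does not if $H<1/2$.
\end{itemize}
\end{theorem}

\begin{proof}
(i) The map $h$ is bi-Lipschitz, and $|\sigma(h(x))-\sigma(h(y))|$ is comparable to $|\beta(x)-\beta(y)|$. So the regularity of points, and conditions (a) and (b) of Proposition \ref{rough}, pass from $\beta$ to $\sigma$. The first claim follows from Theorem \ref{L2}. For the second, take $\beta=f/C$ with $f$ as in the proof of Theorem \ref{sharp}.

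(ii) The function $\Delta(u)=\|\beta_{\cdot+u}-\beta\|_{L^2(\R)}$ is even and subadditive, and the family $\Delta(u)^2/u$ is tight for small $u>0$. Given $\delta>0$, choose $R$ with $\P(\Delta(u)^2>Ru)\le\delta$ for all small $u$.

For small $r$, Markov's inequality shows that the set $\mathcal B=\{u\in\,]0,2r[\,:\Delta(u)^2>Ru\}$ has measure less than $r/2$ with probability at least $1-4\delta$. In that event, for each $u\in\,]0,r[$ there is $v\in\,]0,r[$ with $v\notin\mathcal B$ and $u+v\notin\mathcal B$. So $\Delta(u)^2\le8Rr$, and $D_\R^\beta(r)\le16Rr$. By Fatou's lemma, with probability at least $1-4\delta$ this holds for infinitely many $r=r_k$. Hence $\sum_kr_k/D_\R^\beta(r_k)=\infty$ almost surely, and (i) applies.

(iii) For $H\ge1/2$ the variables $u^{-1}\int_0^1|\beta_{x+u}-\beta_x|^2dx$, $u\le1$, have bounded expectations, so (ii) applies.

For $H<1/2$ we check condition (b) of Proposition \ref{rough} on $]1/4,3/4[$. The upper bound is the usual H\"older continuity. For the lower bound, split an interval of length $r$ into $N$ equal parts. The $N$ normalized increments have a covariance matrix of trace $N$. Its norm is at most $2$, because the correlations of fractional Gaussian noise at nonzero lags are negative and add up to $-1$. By Gaussian concentration, the oscillation on the interval is at least $\frac12(r/N)^H$, except with probability $Ce^{-N/C}$. We take $N=\lceil r^{-\delta}\rceil$ and apply the Borel--Cantelli lemma to all dyadic subintervals of $[0,1]$.
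\end{proof}

\appendix
\section{Some technical results}

\begin{lemma}\label{Lreal}
Let $F$ be a finite measure on $\R$, and $v,\pi\ge0$ Borel functions. Suppose that $\pi(b)\le F(]-\infty,b[)$ and $\pi(b)\le F(]a,b[)+v(a)/(b-a)$ for all $a<b$. Then $\int\pi(b)^2db\le8\int v\,dF$.
\end{lemma}

\begin{proof}
Put $p(b)=F(]-\infty,b[)$ and $q(u)=\inf\{x:F(]-\infty,x])\ge u\}$ for $0<u<F(\R)$. The map $q$ sends Lebesgue measure to $F$. If $0<u<p(b)$, then $q(u)<b$ and $F(]q(u),b[)\le p(b)-u$. Let
\[
\mathcal A=\{(u,b):0<u<p(b),\ (p(b)-u)(b-q(u))\le v(q(u))\}.
\]
The hypothesis with $a=q(u)$ shows that $(u,b)\in\mathcal A$ whenever $0<p(b)-u\le\pi(b)/2$. Hence
\[
\frac{\pi(b)^2}8\le\int(p(b)-u)\one_{\mathcal A}(u,b)\,du .
\]
Fix $u$. Since $p$ is nondecreasing, for every $b_0$ with $(u,b_0)\in\mathcal A$ we have
\[
\int_{-\infty}^{b_0}(p(b)-u)\one_{\mathcal A}(u,b)\,db\le(p(b_0)-u)(b_0-q(u))\le v(q(u)).
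\]
So the integral over all $b$ is at most $v(q(u))$, and Fubini's theorem concludes.
\end{proof}

\begin{lemma}\label{Lenergy}
Let $I$ run over a partition of $\R$ into intervals of length $\ell\le1$.
\begin{itemize}
\item[(i)] If $c_k\le Mr_k^2/\ell^2$, then $r_kG_k(\nu)\ge C_M^{-1}(\ell/r_k)\sum_I\nu(I)^2$.
\item[(ii)] If $c_k\ge c_I>0$ on each $I$ with $\nu(I)>0$, then
$r_kG_k(\nu)\le\sum_{\nu(I)>0}\nu(I)^2\big(\frac{r_k}{\ell c_I}+\frac\ell{r_k}\big)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Take $\varphi=\sum_I\nu(I)\,(1-\dist(\cdot,I)/\ell)^+$. Then $\int\varphi\,d\nu\ge\sum_I\nu(I)^2$ and $Q_k(\varphi)\le C_Mr_k^2\ell^{-1}\sum_I\nu(I)^2$.

(ii) For $\varphi\in H^1$ and $\nu(I)>0$,
\[
\sup_I|\varphi|\le\Big(\frac1\ell\int_I\varphi^2\Big)^{1/2}+\Big(\ell\int_I\varphi'^2\Big)^{1/2}\le\Big(\frac1{\ell c_I}+\frac\ell{r_k^2}\Big)^{1/2}\Big(\int_I(r_k^2\varphi'^2+c_k\varphi^2)\Big)^{1/2}.
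\]
We multiply by $\nu(I)$, sum over $I$, and apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BR} E. Bandini and F. Russo. Weak Dirichlet processes and generalized martingale problems. arXiv preprint, May 2022.
\bibitem{B} M. T. Barlow. One-dimensional stochastic differential equations with no strong solution. \emph{J. London Math. Soc. (2)}, 26:335--347, 1982.
\bibitem{BC} R. F. Bass and Z.-Q. Chen. Stochastic differential equations for Dirichlet processes. \emph{Probab. Theory Related Fields}, 121:422--446, 2001.
\bibitem{CJ} N. Champagnat and P.-E. Jabin. Strong solutions to stochastic differential equations with rough coefficients. \emph{Ann. Probab.}, 46:1498--1541, 2018.
\bibitem{DF} P. Diaconis and J. A. Fill. Strong stationary times via a new form of duality. \emph{Ann. Probab.}, 18:1483--1522, 1990.
\bibitem{FRW} F. Flandoli, F. Russo and J. Wolf. Some SDEs with distributional drift. I. General calculus. \emph{Osaka J. Math.}, 40:493--542, 2003.
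\bibitem{HR} E. Hess-Childs and K. Rowan. Sharp pathwise nonuniqueness for additive SDEs. arXiv:2604.23883, 2026.
\bibitem{HLM} Y. Hu, K. L\^e and L. Mytnik. Stochastic differential equation for Brox diffusion. \emph{Stochastic Process. Appl.}, 127:2281--2315, 2017.
\bibitem{KS} I. Karatzas and S. E. Shreve. \emph{Brownian Motion and Stochastic Calculus}. Springer, second edition, 1991.
\bibitem{LG} J.-F. Le Gall. Applications du temps local aux \'equations diff\'erentielles stochastiques unidimensionnelles. In \emph{S\'eminaire de Probabilit\'es XVII}, Lecture Notes in Math. 986, pages 15--31. Springer, 1983.
\bibitem{LR} Y. Le Jan and O. Raimond. Integration of Brownian vector fields. \emph{Ann. Probab.}, 30:826--873, 2002.
\bibitem{N} S. Nakao. On the pathwise uniqueness of solutions of one-dimensional stochastic differential equations. \emph{Osaka J. Math.}, 9:513--518, 1972.
\bibitem{RY} D. Revuz and M. Yor. \emph{Continuous Martingales and Brownian Motion}. Springer, third edition, 1999.
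\bibitem{RT} F. Russo and G. Trutnau. Some parabolic PDEs whose drift is an irregular random noise in space. \emph{Ann. Probab.}, 35:2213--2262, 2007.
\bibitem{VK} A. Yu. Veretennikov and N. V. Krylov. On explicit formulas for solutions of stochastic equations. \emph{Math. USSR Sb.}, 29:239--256, 1976.
\bibitem{YW} T. Yamada and S. Watanabe. On the uniqueness of solutions of stochastic differential equations. \emph{J. Math. Kyoto Univ.}, 11:155--167, 1971.
\end{thebibliography}

\end{document}
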